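\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\cov}{cov}

\begin{document}

\title{Counting Normal Matrices and Hadamard Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
It is shown that there are $2^{n^2/2+O(n^2/\log n)}$ normal
$(\pm1)$-matrices of order $n$, which proves a conjecture of Deneanu and
Vu, and at most $2^{O(n^2/\log n)}$ Hadamard matrices of order $n$.
\end{abstract}

{\small
\noindent
{\it Key words and phrases:} normal matrix, Hadamard matrix,
self-orthogonal code, lattice, weight enumerator
\\
\noindent
{\it 2020 Mathematics Subject Classification:}
Primary: 05B20; Secondary: 11H06, 60B20
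}

\section{Introduction}

Many combinatorial structures are described by matrices whose rows have
prescribed inner products. Over a finite field, such objects can often be
counted exactly, as self-dual codes are by the mass formula. Much less is
known for matrices with small integer entries, and two basic examples are
Hadamard matrices and normal matrices.

The {\em Gram matrix} of a real matrix $X$ is $XX^T$. A {\em Hadamard
matrix} of order $n$ is an $n\times n$ $(\pm1)$-matrix with Gram matrix
$nI_n$. We write $H(n)$ for the number of these matrices. A real square
matrix $A$ is {\em normal} if $AA^T=A^TA$. For a finite set $S$ of
integers, we write $N_S(n)$ for the number of normal $n\times n$ matrices
with entries in $S$. Equivalent matrices are counted separately throughout.

Symmetric matrices give $N_{\{\pm1\}}(n)\ge2^{n(n+1)/2}$. Deneanu and
Vu~\cite{DV} proved that $N_{\{\pm1\}}(n)\le2^{(0.698+o(1))n^2}$, and they
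conjectured that the correct constant is $1/2$. Their constant was
slightly lowered by Ferber, Jain and Zhao~\cite{FJZ}. In the same paper,
the elementary bound $H(n)\le2^{n(n+1)/2}$ was improved to
$2^{(1-\varepsilon)n^2/2}$ for a small $\varepsilon>0$ and large $n$, and
the problem of proving $H(n)\le2^{o(n^2)}$ was raised. These are the best
earlier bounds known to us.

In this paper we prove the conjecture of~\cite{DV} and solve the problem
of~\cite{FJZ}.

\begin{thm}\label{thm:normal}
Let $S$ be a fixed set of $\sigma\ge2$ integers. Then
\[
N_S(n)=\sigma^{n^2/2+O(n^2/\log n)}.
\]
In particular, a uniformly random $n\times n$ $(\pm1)$-matrix is normal
with probability $2^{-(1/2+o(1))n^2}$.
\end{thm}

\begin{thm}\label{thm:gram}
For every $K\ge1$ there is a constant $C$ with the following property.
Let $n\ge2$, let $G$ be an $n\times n$ matrix, and let $D_1,\dots,D_n$ be
balls of radius $K\sqrt n$ in $\RR^n$. Then at most $\exp(Cn^2/\log n)$
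integer matrices have Gram matrix $G$ and $l$-th row in $D_l$ for all $l$.
In particular,
\[
H(n)\le2^{O(n^2/\log n)}.
\]
\end{thm}

For general $G$, the order $n^2/\log n$ in Theorem~\ref{thm:gram} is best
possible (see Section~\ref{Sec:more}).

The plan of the proof resembles the classification of self-dual
codes by Harada and Munemasa~\cite{HM}, whose method is in turn related to
earlier work of Huffman. They pass to a subcode of codimension one, and
they describe an extension by a linear functional on a code already known,
after which the extension is essentially forced. They proceed in stages,
and a mass formula for weight enumerators tells when a stage is complete.
We also proceed in stages, but over $\ZZ$. Their mass formula does not apply there,
and we use two inequalities: a bound on determinants, which ends
each stage, and a bound for weight enumerators of lattices. The latter is a
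variant of the reverse Minkowski theorem of Regev and
Stephens-Davidowitz~\cite{RS}. The use of a few greedily chosen elements to
confine all the others goes back to Kleitman and Winston~\cite{KW}.

\section{Preliminaries}

\subsection{Lattices}

A {\em lattice} is a discrete subgroup $\Lambda$ of a Euclidean space, not
necessarily of full rank. Its covolume in its real span $\RR\Lambda$ is
denoted by $\det\Lambda$, with $\det\{0\}=1$. Its dual lattice in
$\RR\Lambda$ is denoted by $\Lambda^*$. Only finitely many sublattices of
$\Lambda$ have determinant below a given bound.

A sublattice $M$ is {\em primitive} if $M=\Lambda\cap\RR M$. In this case
$\Lambda/M$ denotes the orthogonal projection of $\Lambda$ to $M^\perp$,
and $\det\Lambda=\det M\cdot\det(\Lambda/M)$. If $M$ and $M'$ are
primitive, then the projection $M/(M\cap M')\to(M+M')/M'$ is bijective and
does not increase volumes. Hence
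\begin{equation}\label{eq:sub}
\det(M\cap M')\det(M+M')\le\det M\det M'.
\end{equation}
The map $P\mapsto M\cap P^\perp$ is a bijection from the primitive
sublattices of $M^*$ to those of $M$. Since $M\cap P^\perp$ is the dual of
$M^*/P$, we have
\begin{equation}\label{eq:dual}
\rk(M\cap P^\perp)=\rk M-\rk P,\quad
\det(M\cap P^\perp)=\det M\det P.
\end{equation}
We call a lattice {\em sparse} if all its sublattices have determinant at
least $1$. A sparse lattice of determinant $1$ is called {\em stable}.

\subsection{A bound for weight enumerators}

For $s>0$, the {\em weight enumerator} of a discrete set $Z$ is
\[
W_Z(s)=\sum_{x\in Z}e^{-\pi|x|^2/s^2}.
\]
Poisson summation gives $W_{z+\Lambda}(s)\le W_\Lambda(s)$ for every
vector $z$. Summing over the cosets of a primitive sublattice $M$, we obtain
\begin{equation}\label{eq:prod}
W_\Lambda(s)\le W_M(s)W_{\Lambda/M}(s).
\end{equation}

Let $\gamma_s$ be the probability measure on $\RR^n$ with density
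$g(x)=s^{-n}e^{-\pi|x|^2/s^2}$. The mean of $|x|^2$ under $\gamma_s$ is
$ns^2/(2\pi)$. Let $\cov(U,V)$ be the least number of translates of $V$
needed to cover $U$. We use the following three theorems on a convex body
$V=-V$ in $\RR^n$.
\begin{itemize}
\item[(A)] (Anderson~\cite{An})
$\gamma_s(z+V)\le\gamma_s(V)$ for all $z\in\RR^n$.
\item[(B)] (Cordero-Erausquin, Fradelizi and Maurey~\cite{CFM})
The function $u\mapsto\gamma_s(e^{uT}V)$ is log-concave on $\RR$ for every
real diagonal matrix $T$, and hence for every real symmetric matrix $T$.
\item[(P)] (Pisier~\cite[Chapter 7]{Pi})
There is an ellipsoid $E=-E$ such that $\cov(V,uE)$ and $\cov(E,uV)$ are
at most $e^{an/u}$ for all $u\ge1$, where $a\ge1$ is an absolute constant.
\end{itemize}

\begin{lem}\label{lem:convex}
There is an absolute constant $c$ such that, for every convex body $V=-V$
of volume $1$ in $\RR^n$, some $A\in\SL(n,\RR)$ satisfies
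$\gamma_s(AV)\ge e^{-cns}$ for all $s>0$.
\end{lem}
\begin{proof}
After applying an element of $\SL(n,\RR)$, we may assume that the
ellipsoid $E$ in (P) is a ball. The case $u=1$ shows that its volume is at
least $e^{-an}$. Hence its radius is at least $b\sqrt n$ for an absolute
constant $b>0$. Put $v=ans/b$.

Suppose that $s\le b$. The ball of radius $s\sqrt n$ about $0$ has measure
at least $1/2$ by Markov's inequality. By (P) with $u=b/s$, it is covered
by at most $e^v$ translates of $V$. Thus (A) gives
$\gamma_s(V)\ge e^{-v}/2$, which is at least $e^{-3v}$ if $v\ge1/2$.

If $v<1/2$, take $u=2an$ in (P). Then $E$ lies in a single translate of
$uV$, so $E\subset uV$ by symmetry and convexity. Hence $V$ contains the
ball of radius $b/(2a\sqrt n)$ about $0$, and Markov's inequality gives
$\gamma_s(V)\ge1-v^2\ge e^{-3v}$.

Finally, if $s>b$, comparison of the densities gives
\[
\gamma_s(V)\ge(b/s)^n\gamma_b(V)\ge e^{-ns/b-3an}\ge e^{-4v}.
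\]
We may therefore take $c=4a/b$.
\end{proof}

The theorem of~\cite{RS} states that $W_\Lambda(s)\le3/2$ for a sparse
lattice of rank $n$ and $s=1/(10(\log n+2))$. We need a bound which loses
no logarithm when $s$ is a small constant. The following proof is that
of~\cite{RS}, with Lemma~\ref{lem:convex} as the input from convex geometry.
The way (B) is used is due to Bobkov~\cite{Bo}, and
inequality~(\ref{eq:WF}) is from~\cite{CDLP}.

\begin{lem}\label{lem:W}
If $\Lambda$ is a sparse lattice of rank $n$, then
$W_\Lambda(s)\le e^{cns}$ for all $s>0$.
\end{lem}
\begin{proof}
Fix $s$. Let $V(\Lambda)$ be the Voronoi cell of $\Lambda$ in
$\RR\Lambda$, and put $F(\Lambda)=\gamma_s(V(\Lambda))$. The Voronoi cell
consists of shortest coset representatives, so no fundamental domain has
larger measure. For $\Lambda\subset\RR^n$, $V=V(\Lambda)$ and
$A\in\SL(n,\RR)$, we have
\begin{equation}\label{eq:F}
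F(A\Lambda)=\int_V\max_{y\in\Lambda}g(A(x-y))\,dx.
\end{equation}
For $A$ near $I_n$ and $x\in V$, the maximum is attained in a fixed finite
subset of $\Lambda$. Hence the integrand is Lipschitz in $A$ near $I_n$,
uniformly in $x$. In particular, $F$ is continuous.

We show by induction on $n$ that $F\ge e^{-cns}$ on the set of stable
lattices of rank $n$ in $\RR^n$. This set is compact by Mahler's
criterion, so it suffices to consider a lattice $\Lambda$ at which $F$ is
smallest.

Suppose that $\Lambda$ has a sublattice $M$ with $0<\rk M<n$ and
$\det M=1$. Then $M$ is primitive, and $M$ and $\Lambda/M$ are stable.
Since $V(M)\times V(\Lambda/M)$ is a fundamental domain for $\Lambda$, we
have $F(\Lambda)\ge F(M)F(\Lambda/M)\ge e^{-cns}$.

Otherwise, $A\Lambda$ is stable for all $A\in\SL(n,\RR)$ near $I_n$. Let
$T$ be a symmetric matrix of trace $0$, and put
\[
f_1(u)=F(e^{uT}\Lambda),\qquad
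f_2(u)=\gamma_s(e^{uT}V)=\int_Vg(e^{uT}x)\,dx.
\]
If $x$ is an interior point of $V$, then the maximum in (\ref{eq:F}) is
attained at $y=0$ for all $A$ sufficiently near $I_n$. By dominated
convergence, $f_1'(0)$ exists and equals $f_2'(0)$. Since $f_1$ has a local
minimum at $0$, we get $f_2'(0)=0$, and (B) gives $f_2(1)\le f_2(0)$.
Every $A\in\SL(n,\RR)$ has the form $Ue^T$ with $U$ orthogonal and $T$ as
above. Thus $F(\Lambda)\ge\gamma_s(AV)$ for all such $A$, and
Lemma~\ref{lem:convex} completes the induction.

Since $V=-V$ and $g(y+x)+g(y-x)\ge2e^{-\pi|y|^2/s^2}g(x)$, every lattice
satisfies
\begin{equation}\label{eq:WF}
1=\sum_{y\in\Lambda}\gamma_s(y+V)\ge W_\Lambda(s)F(\Lambda).
\end{equation}
This proves the lemma for stable lattices.

Now let $\Lambda\ne\{0\}$ be sparse. Shrink it by a scalar until some
nonzero sublattice $M$ has determinant $1$. This does not decrease
$W_\Lambda(s)$. Then $M$ is primitive and stable, and $\Lambda/M$ is sparse.
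The result follows from (\ref{eq:prod}) by induction on the rank.
\end{proof}

\begin{lem}\label{lem:ball}
Let $\Lambda$ be a sparse lattice of rank at most $n$. A ball of radius
$r>0$ contains at most $\exp((c+\pi)(nr)^{2/3})$ points of any translate
of $\Lambda$.
\end{lem}
\begin{proof}
We may assume that the ball is centered at $0$. The number of points of
$z+\Lambda$ in it is at most
$e^{\pi r^2/s^2}W_{z+\Lambda}(s)\le e^{\pi r^2/s^2+cns}$.
Take $s=(r^2/n)^{1/3}$.
\end{proof}

\subsection{Building-up method}

Fix $K\ge1$, let $n\ge2$, and consider a form
\[
B(x,y)=\sum_{i=1}^n\epsilon_ix_iy_i\qquad(\epsilon_i=\pm1).
\]
A {\em self-orthogonal code} is a subgroup $R$ of $\ZZ^n$ such that
$B(x,y)=0$ for all $x,y\in R$. Lengths, determinants, duals and the symbol
$\perp$ continue to refer to the Euclidean inner product. Implied constants
in the remaining lemmas depend only on $K$.

For $t\ge1$ and lattices $M\subset\Lambda\subset\ZZ^n$, define
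\[
\phi_t(M)=\rk M\cdot\log t-\log\det M,\qquad
\Phi_t(\Lambda)=\max_{M\subset\Lambda}\phi_t(M).
\]
The maximum is attained, and only at primitive sublattices of $\Lambda$.
This maximization underlies the canonical filtration of Stuhler~\cite{St}
and Grayson~\cite{Gr}. Since $\ZZ^n$ is sparse, we have
\begin{equation}\label{eq:Phi}
0\le\Phi_t(\Lambda)\le n\log t.
\end{equation}
For $x\in\ZZ^n$, put $\Lambda_x=\{v\in\Lambda\mid B(v,x)=0\}$. We say that
$x$ is {\em $t$-light} for $\Lambda$ if
\[
\Phi_{2t}(\Lambda)-\Phi_{2t}(\Lambda_x)\le\tfrac18\log n.
\]

\begin{lem}\label{lem:stop}
Let $x_1,\dots,x_m\in\ZZ^n$ and $t\ge1$. There is a set
$I\subset\{1,\dots,m\}$ with $\#I\le8n\log(2t)/\log n$ such that every
$x_l$ is $t$-light for
\[
\Lambda(I)=\{v\in\ZZ^n\mid B(v,x_i)=0\text{ for all }i\in I\}.
\]
\end{lem}
\begin{proof}
Start with $I=\emptyset$. As long as some $x_l$ is not $t$-light for
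$\Lambda(I)$, add $l$ to $I$. Each step lowers $\Phi_{2t}(\Lambda(I))$ by
more than $\frac18\log n$, so (\ref{eq:Phi}) bounds the number of steps.
\end{proof}

The next lemma is the main step. It says that there are few light vectors
modulo a self-orthogonal code.

\begin{lem}\label{lem:light}
Let $\Lambda\subset\ZZ^n$ be a lattice and let $1\le t\le n^{1/8}$. There
is a self-orthogonal code $R=R(\Lambda,t)$ with the following property. For
every $z\in\ZZ^n$ and every ball $D$ of radius $K\sqrt n$, the vectors of
$(z+\Lambda)\cap D$ which are $t$-light for $\Lambda$ lie in at most
$\exp(O(nt^{-2/3}))$ cosets of $R$.
\end{lem}
\begin{proof}
Choose $M\subset\Lambda$ with $\phi_t(M)=\Phi_t(\Lambda)$. Comparing $M$
with the sublattices of $\Lambda$ containing it, we see that
$t^{-1}(\Lambda/M)$ is sparse. Comparing $M$ with its own sublattices and
using (\ref{eq:dual}), we see that $tM^*$ is sparse. Put
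\[
R=\{v\in M\mid B(v,w)=0\text{ for all }w\in M\}.
\]
This is a self-orthogonal code.

For $x\in\ZZ^n$, let $p(x)$ be the orthogonal projection of $x$ to
$M^\perp$. Let $\alpha(x)\in M^*$ be the vector representing the linear
functional $v\mapsto B(v,x)$ on $M$. It is obtained by changing the signs
of some coordinates of $x$ and projecting to $\RR M$. Thus $p$ and $\alpha$
extend to linear maps on $\RR^n$ which do not increase lengths.

Let $x,x'\in z+\Lambda$. If $p(x)=p(x')$, then
$x-x'\in\Lambda\cap\RR M=M$. If also $\alpha(x)=\alpha(x')$, then
$x-x'\in R$. Hence it suffices to count the values of $p$ and $\alpha$ on
the $t$-light vectors of $(z+\Lambda)\cap D$.

The values of $p$ lie in a translate of $\Lambda/M$ and in a ball of
radius $K\sqrt n$. By Lemma~\ref{lem:ball} with $r=K\sqrt n/t$, their
number is at most $\exp(O(nt^{-2/3}))$.

To count the values of $\alpha$, let $x$ be $t$-light, and choose
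$M'\subset\Lambda_x$ with $\phi_{2t}(M')=\Phi_{2t}(\Lambda_x)$. Then $M'$
is primitive in $\Lambda_x$, and hence in $\Lambda$. By (\ref{eq:sub}),
\begin{align*}
\phi_{2t}(M)-\phi_{2t}(M\cap M')
&\le\phi_{2t}(M+M')-\phi_{2t}(M')\\
&\le\Phi_{2t}(\Lambda)-\Phi_{2t}(\Lambda_x)\le\tfrac18\log n.
\end{align*}
Put $P=M^*\cap(M\cap M')^\perp$ and $d=\rk P$. We have $\alpha(x)\in P$
because $M'\subset\Lambda_x$. By (\ref{eq:dual}), the inequality above
says that $2^d\det(tP)\le n^{1/8}$. Since $tP\subset tM^*$ is sparse, it
follows that
\[
\det(tP)\le n^{1/8},\qquad
d\le\tfrac18\log_2n\le\min\{\log n,\,n^{1/8}\}.
\]

We claim that $tP$ has a basis of vectors of length at most $n^{1/4}$.
Suppose that $b_1,\dots,b_{i-1}$ have been chosen and form a basis of a
primitive sublattice $Q$ of $tP$, where $i\le d$. Since $\det Q\ge1$, we
have $\det(tP/Q)\le n^{1/8}$. By Minkowski's theorem, a shortest nonzero
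vector of $tP/Q$ has length at most $\sqrt d\,n^{1/8}$. Lift it to a vector
$b_i\in tP$ whose Gram--Schmidt coefficients with respect to
$b_1,\dots,b_{i-1}$ lie in $[-1/2,1/2]$. Then $Q+\ZZ b_i$ is again
primitive. In the resulting basis, all Gram--Schmidt vectors have length at
most $\sqrt d\,n^{1/8}$, so $|b_i|\le dn^{1/8}\le n^{1/4}$, as claimed.

By Lemma~\ref{lem:ball}, the lattice $tM^*$ has at most $\exp(O(n^{5/6}))$
vectors of length at most $n^{1/4}$. Hence, as $x$ varies, at most
$\exp(O(n^{5/6}\log n))$ lattices $P$ occur. Distinct points of $P$ are at
distance at least $1/t$, so $P$ has at most
\[
(1+2tK\sqrt n)^d\le\exp(O(\log^2n))
\]
points in $\alpha(D)$. Thus $\alpha$ takes at most
$\exp(O(n^{5/6}\log n))$ values. Since $nt^{-2/3}\ge n^{11/12}$, the lemma
follows.
\end{proof}

\section{Counting normal matrices and Hadamard matrices}

We now prove Theorems~\ref{thm:normal} and~\ref{thm:gram}. In both we may
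assume that $n$ is large. We apply Lemmas~\ref{lem:stop}
and~\ref{lem:light} in stages with increasing $t$, and the vectors needed
at each stage are taken from the lists produced by the preceding one.

\begin{lem}\label{lem:mass}
Let $n$ be sufficiently large and let $m\le n$. Let
$\Omega_1,\dots,\Omega_m$ be subsets of $\ZZ^n$, each contained in a ball
of radius $K\sqrt n$. Let $q\ge1$, and suppose that no coset of a
self-orthogonal code contains more than $q$ points of any $\Omega_l$. Let
$\cX\subset\Omega_1\times\dots\times\Omega_m$ be a set of tuples
$(x_1,\dots,x_m)$ which all have the same matrix $G=(B(x_i,x_l))$.

Then $\cX$ can be partitioned into parts $Y$, each equipped with a set
$I(Y)\subset\{1,\dots,m\}$ and a self-orthogonal code $R(Y)$, so that the
following hold.
\begin{itemize}
\item[\rm(i)] If $(x_l),(x'_l)\in Y$, then $x_l-x'_l\in R(Y)$ for all $l$,
and $x_l=x'_l$ for $l\in I(Y)$.
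\item[\rm(ii)] $\#I(Y)=O(n(\log\log n)^2/\log n)$.
\item[\rm(iii)] $\sum_Yq^{-\#I(Y)}\le\exp(O(n^2/\log n))$.
\end{itemize}
\end{lem}
\begin{proof}
Let $h$ be the least integer with $4^h\ge\log n$, and put $t_j=8^j$ for
$0\le j\le h$. Then $t_h\le n^{1/8}$ since $n$ is large. Fix one code
$R(\Lambda,t)$ as in Lemma~\ref{lem:light} for each pair $(\Lambda,t)$.

For each tuple in $\cX$ and each $j$, choose a set $I_j$ by
Lemma~\ref{lem:stop} with $t=t_j$. Then
\begin{equation}\label{eq:Ij}
\#I_j\le\frac{24(j+1)n}{\log n}.
\end{equation}
Put $I=I_0\cup\dots\cup I_h$ and $R_j=R(\Lambda(I_j),t_j)$. Place two
tuples in the same part $Y$ if they have the same sets $I_0,\dots,I_h$, the
same vectors $x_i$ $(i\in I)$, and the same cosets $x_l+R_h$
$(1\le l\le m)$. Note that $R_h$ is determined by the first two items.
With $I(Y)=I$ and $R(Y)=R_h$, statement (i) is clear, and (ii) follows from
(\ref{eq:Ij}).

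For (iii), fix $I_0,\dots,I_h$, and count the parts with these sets.
Suppose that the vectors $x_i$ $(i\in I_j)$ are known. Then $\Lambda(I_j)$
and $R_j$ are known. For every $l$, the coset $x_l+\Lambda(I_j)$ is also
known, since it is determined by the entries $B(x_i,x_l)$ $(i\in I_j)$ of
$G$. As $x_l$ is $t_j$-light for $\Lambda(I_j)$, Lemma~\ref{lem:light}
leaves at most $\exp(O(4^{-j}n))$ possibilities for $x_l+R_j$. Each of
these leaves at most $q$ possibilities for $x_l$.

By Lemma~\ref{lem:ball} applied to $\ZZ^n$, there are at most $e^{O(n)}$
choices for each $x_l$ with $l\in I_0$. For $j=1,\dots,h$ in turn, the
preceding paragraph gives at most $q\exp(O(4^{-(j-1)}n))$ choices for each
$x_l$ with $l\in I_j$ which has not yet been chosen. It then gives at most
$\exp(O(4^{-h}n))$ choices for each of the $m$ cosets $x_l+R_h$. By
(\ref{eq:Ij}), the number of parts with the given sets is at most
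\[
q^{\#I}\exp\Big(O\Big(\frac{n^2}{\log n}\sum_{j=0}^h\frac{j+1}{4^j}
+\frac{mn}{4^h}\Big)\Big)
\le q^{\#I}\exp(O(n^2/\log n)).
\]
There are at most $2^{m(h+1)}\le\exp(O(n\log\log n))$ choices for the
sets, and (iii) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gram}]
Let $B$ be the standard inner product, let $\Omega_l=D_l\cap\ZZ^n$, and let
$\cX$ be the set of matrices to be counted, regarded as tuples of rows. The
only self-orthogonal code is $\{0\}$. Hence Lemma~\ref{lem:mass} applies
with $q=1$, and every part consists of one matrix by (i). Now (iii) is the
required bound. For Hadamard matrices, take $G=nI_n$, $K=1$ and balls
centered at $0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:normal}]
Symmetric matrices give $N_S(n)\ge\sigma^{n(n+1)/2}$. For the upper bound,
we use the fact that an affine subspace of dimension $d$ contains at most
$\sigma^d$ points with all coordinates in $S$ (cf.~\cite{Od}). Indeed, its
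points are determined by a suitable set of $d$ coordinates.

On $\RR^{2n}=\RR^n\oplus\RR^n$, take
\[
B((u,v),(u',v'))=u\cdot u'-v\cdot v'.
\]
For a real $n\times n$ matrix $A$, let $x_l(A)$ be the $l$-th row of the
$n\times2n$ matrix $(\,A\ \ A^T\,)$. Then
\[
B(x_i(A),x_l(A))=(AA^T-A^TA)_{il}.
\]
Thus an integer matrix $A$ is normal if and only if $(\,A\ \ A^T\,)$
generates a self-orthogonal code.

The form $B$ vanishes on the real span of a self-orthogonal code. This span
therefore meets $\RR^n\oplus\{0\}$ trivially and has dimension at most $n$.
Hence Lemma~\ref{lem:mass} applies in dimension $2n$ to the tuples
$(x_l(A))$ of the normal matrices with entries in $S$, with
\[
m=n,\quad\Omega_l=S^{2n},\quad K=\max_{y\in S}|y|,\quad G=0,\quad
q=\sigma^n.
\]

Consider a part $Y$, and put $k=\#I(Y)$. Let $U$ be the vector space of real
$n\times n$ matrices $E$ such that $x_l(E)$ lies in the real span of $R(Y)$
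for all $l$, and $x_l(E)=0$ for $l\in I(Y)$. By (i), the matrices belonging
to $Y$ lie in a single coset of $U$.

Every $E\in U$ is normal, and its rows and columns indexed by $I(Y)$ are
zero. Deleting these rows and columns identifies $U$ with a vector space of
normal matrices of order $n-k$. A nilpotent normal matrix is zero, so this
space meets the space of strictly upper triangular matrices trivially.
Hence
\[
\dim U\le\frac{(n-k)(n-k+1)}2=\frac{n(n+1)}2-kn+\frac{k(k-1)}2.
\]
By (ii), we have $k^2=O(n^2/\log n)$. It follows that
\[
\#Y\le\sigma^{\dim U}\le\sigma^{n^2/2+O(n^2/\log n)}\,q^{-\#I(Y)}.
\]
Summing over $Y$ and using (iii), we obtain the upper bound.
\end{proof}

\section{Some consequences and lower bounds}
\label{Sec:more}

The Gram matrix of a weighing matrix, or of the incidence matrix of a
symmetric design, is determined by the parameters. By
Theorem~\ref{thm:gram}, there are at most $2^{O(n^2/\log n)}$ weighing
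matrices of order $n$, and the same bound holds for symmetric designs on
$n$ points.

The bound also holds for strongly regular graphs on $n$ vertices. Indeed,
let $A$ be the adjacency matrix of such a graph with parameters
$(n,k,\lambda,\mu)$, and put $X=2A+(\mu-\lambda)I_n$. Then
\[
XX^T=\big(4(k-\mu)+(\mu-\lambda)^2\big)I_n+4\mu J_n,
\]
where $J_n$ is the all-one matrix. Each row of $X$ is within distance
$2\sqrt n$ of the corresponding row of $(\mu-\lambda)I_n$. Hence
Theorem~\ref{thm:gram} applies to each parameter set, and there are at most
$n^3$ of these.

Next we show that Theorem~\ref{thm:gram} is sharp up to the constant $C$,
even for $(\pm1)$-matrices. Put $m=\lfloor n/\log_2(n+1)\rfloor$. There are
$2^{mn}$ $(\pm1)$-matrices of order $n$ whose last $n-m$ rows equal the
first row. The Gram matrix of such a matrix is determined by $\binom m2$
inner products, each of which takes at most $n+1$ values. So at most
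$2^{mn/2}$ Gram matrices occur, and one of them occurs at least $2^{mn/2}$
times. Together with Theorem~\ref{thm:gram}, this gives
\[
\max_G\#\{X\in\{\pm1\}^{n\times n}\mid XX^T=G\}=2^{\Theta(n^2/\log n)}.
\]

Our last remark concerns the true size of $H(n)$, which we have not
determined. It was conjectured in~\cite{FJZ} that $H(n)\le2^{O(n\log n)}$.
This is too strong, as one sees by iterating the classical doubling
construction (see~\cite{LLT} for earlier lower bounds of this kind). Let
$x_i$ and $y_i$ be the rows of two Hadamard matrices of order $n$.
Partition $\{1,\dots,2n\}$ into pairs $\{a_i,b_i\}$ with $a_i<b_i$ and
$a_1<\dots<a_n$. The matrix with $(x_i,y_i)$ in row $a_i$ and $(x_i,-y_i)$
in row $b_i$ is a Hadamard matrix of order $2n$. Its left half determines
the partition, and then both original matrices can be read off. Hence
\[
H(2n)\ge1\cdot3\cdots(2n-1)\,H(n)^2\ge(n/4)^nH(n)^2.
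\]
Thus $u_k=2^{-k}\log_2H(2^k)$ satisfies $u_0=1$ and
$u_{k+1}\ge u_k+(k-2)/2$, so that $u_k\ge k(k-5)/4$. When $n$ is a power
of $2$, we therefore have
\[
\tfrac14n(\log_2n)(\log_2n-5)\le\log_2H(n)\le O(n^2/\log n).
\]

\end{document}
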